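# Hénon-like endomorphisms are regular or stochastic for most parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maps $(x,y)\mapsto(x^2+a,0)+B(x,y,a)$ of $\mathbb R\times\mathbb R^{d-1}$, where $B$ is $C^2$-small and no invertibility is assumed. We exclude a subset of $[-2,1/4]$ whose measure tends to $0$ with the norm of $B$. For every remaining parameter the map has a physical measure. It is carried by a sink if the quadratic map has one, and it is a hyperbolic SRB measure otherwise. Thus the Benedicks–Carleson theorem extends from neighborhoods of Misiurewicz parameters to the whole quadratic family. An example shows that the excluded set cannot in general have measure zero.

---

Let $d\ge2$, let $\mathbb B$ be the closed unit ball of $\mathbb R^{d-1}$, and put $X=[-3,3]\times\mathbb B$. This paper concerns the families
$$f=f_a:(x,y)\mapsto(P_a(x),0)+B(x,y,a),\qquad P_a(x)=x^2+a,$$
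where $B:X\times[-3,3]\to\mathbb R^d$ is of class $C^2$ and is bounded by $b$, as are its first two derivatives. Let $\mathcal K_a$ be the set of points whose orbit stays in $X$. Let $\mathcal N$ be the set of $a\in[-2,1/4]$ for which $P_a$ has no attracting cycle.

**Theorem A (Main).** *Given $d\ge2$, $\eta>0$ and $q\ge1$, the following holds for all small $b$ and every $B$ as above. There is a Borel set $\Omega_B\subset[-2,1/4]$, whose complement has measure less than $\eta$, such that $f_a$ has an ergodic physical measure $\mu_a$ for every $a\in\Omega_B$. Moreover:*

1. *If $a\notin\mathcal N$, then $\mu_a$ is carried by a sink, which is the only sink in $X$. Its basin has full volume in $\mathcal K_a$.*
2. *If $a\in\mathcal N$, there is no sink in $X$, and $\mu_a$ is an SRB measure with one positive and $d-1$ negative Lyapunov exponents. Its basin misses a subset of $\mathcal K_a$ of volume less than $\eta$.*
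3. *If $a\in\mathcal N$ and $|\det Df_a|\ge b^q$ on $X$, this basin has full volume in $\mathcal K_a$.*

In particular, the set of $a\in[-2,1/4]$ with a physical SRB measure converges in measure to $\mathcal N$ as $b\to0$, uniformly in $B$. Since $-2$ is a one-sided density point of $\mathcal N$, this contains the main theorem of Berger [Be1]. Item 3 applies to the Hénon family, $B=(\epsilon y,\pm\epsilon x)$.

One cannot take $\eta=0$, even if finitely many attractors are allowed.

**Theorem B.** *For every $b>0$ there are a $C^\infty$ map $B$ of $C^2$-norm at most $b$ and an open interval $I\subset(-2,-1)$ such that $f_a$ has infinitely many sinks for every $a\in I$.*

## Introduction

### 0.1. History

Jakobson [J] proved that $P_a$ has an absolutely continuous invariant probability for a set of parameters of positive measure. Lyubich [Ly] proved that almost every $P_a$ has either such a measure or an attracting cycle. Avila and Moreira [AM] showed that in the first case the Collet–Eckmann condition holds almost surely.

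In dimension two, Benedicks and Carleson [BC] found strange attractors for Hénon maps near $a=-2$. Their theorem was extended to $C^3$ families and to higher dimension in [MV, V]. The SRB measure was constructed in [BY], and its basin was shown to be full in [BV]. Wang and Young [WY1, WY2] treated $C^3$ families of embeddings near any Misiurewicz map, in any dimension. Takahasi [Ta] obtained non-uniform hyperbolicity for surface endomorphisms. Berger [Be1] obtained physical SRB measures for $C^2$ surface endomorphisms near $a=-2$.

All these results start from a Misiurewicz parameter and work in a neighborhood of it whose size is not controlled. Misiurewicz parameters have measure zero [Sa], so these results do not tell what proportion of $\mathcal N$ survives a perturbation. Theorem A says that the proportion tends to one. To my knowledge this is new even for the Hénon family.

Other families with infinitely many sinks at every parameter appear in [Be2, BMP]. The point of Theorem B is that the family is $C^2$-close to $(P_a,0)$ as a function of $(x,y,a)$.

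### 0.2. Current developments

The *basin* of an invariant probability $\mu$ is the set of points whose empirical measures converge to $\mu$. The measure is *physical* if its basin has positive volume.

Let $\hat f$ be the shift on the space of backward orbits $(z_0,z_{-1},\dots)$, and let $\hat\mu$ be the lift of $\mu$. An *unstable set* is a class of backward orbits that approach each other exponentially fast. An ergodic $\mu$ with a positive exponent is *SRB* if the conditional measures of $\hat\mu$ on local unstable manifolds are absolutely continuous. We shall prove this in the following form.

> **(SRB)** Let $Z$ be a Borel set such that, for every unstable set $W$, the $0$-coordinate projection of $Z\cap W$ has zero length. Then $\hat\mu(Z)=0$.

This suffices, because the singular parts of the conditional measures are carried by such a set $Z$.

### 0.3. Open questions

Palis' conjecture [P] predicts finitely many attractors for almost every parameter of a typical family. For the Hénon family with a fixed Jacobian, this is not proved here. Theorem A is an asymptotic version, and the family of Theorem B is not typical.

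Berger [Be1] asks whether the basin is full for endomorphisms. Item 3 gives a positive answer, at the parameters selected here, under a lower bound on the Jacobian. For maps with singularities we only obtain item 2.

### 0.4. Sketch of proof

Part I defines a *critical pair* of order $r$. It is a point with a vector that was not contracted much in its recent past and is folded to within $e^{-r}$ in its future. Since $f$ is nearly of rank one, these pairs fall into $e^{\theta r}$ classes, where $\theta\to0$ with $b$.

Two features keep the proof short. First, a return close to the fold is itself a critical pair, so no separate binding point has to be found. Second, parameters are compared two at a time, so no critical point has to be continued.

Part II proves one large deviation estimate. We apply it in the parameter to select $\Omega_B$, and along curves to construct $\mu_a$. Part III contains the analytic bounds and does not use the parameter selection.

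Several ingredients are borrowed.

- Free and bound periods, large deviations, and the small number of critical orbits to follow go back to [BC]; see also [WY1, Be1].
- Distortion sums and essential returns are used as in [Ts, GS].
- Critical pairs and their classes are modelled on the critical approximations and sample points of [Ta].
- Lemmas 2.2 and 6.3 are variants of the contracted direction fields of [BC, WY1] and of the Lipschitz projection of [Be1].
- Hyperbolic times are used as in [ABV], and close returns as in [BV].

# Part I. Critical pairs and itineraries

## 1. Quadratic maps

Write $P=P_a$, and let $\beta$ be its larger fixed point. For almost every $a\in\mathcal N$ there are $c,\lambda>0$ such that, for all $n\ge0$,
$$|DP^n(a)|\ge ce^{\lambda n},\qquad |P^n(a)|\ge c(n+1)^{-2},\tag{1}$$
$$P^n(x)=0\ \Rightarrow\ |DP^n(x)|\ge ce^{\lambda n},\tag{2}$$
$$\Big|\sum_{j\ge0}1/DP^j(a)\Big|\ge c.\tag{3}$$
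Here (1) is [AM, Theorems A and B]. Its first inequality implies (2) by [NS], and it implies (3) by [Le, Corollary 1(b)], in both cases after decreasing the constants.

Fix a compact set $\Lambda\subset\mathcal N\cap(-2,-1]$, with $\mathrm{Leb}(\mathcal N\setminus\Lambda)<\eta/4$, on which (1)–(3) hold with the same $c,\lambda\in(0,1)$.

We also use classical facts from [MS]: the minimum principle, the Koebe principle, and Mañé's theorem that orbits avoiding a neighborhood of $0$ and of the non-repelling cycles are uniformly expanding. For $a\in\Lambda$, all cycles are repelling and the preimages of $0$ are dense in $[-\beta,\beta]$.

The next two lemmas are proved in §8.

**Lemma 1.1.** *There is $\delta_1>0$ such that the following holds for $a\in\Lambda$ and $\delta\le\delta_1$. If $|P^j(x)|\ge\delta/2$ for $j<n$ and $|P^n(x)|\le\delta$, then $|DP^n(x)|\ge\frac c9e^{\lambda n}$.*

**Lemma 1.2.** *Put $A_0=2/\lambda$. For $r$ large and $a\in\Lambda$, let $\bar p$ be the first time with $|DP^{\bar p}(a)|\ge2e^{3r/2}$. Then $r\le\bar p\le A_0r-1$ and*
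$$\sum_{k<\bar p}|DP^k(a)/P^k(a)|\le e^{2r}/100.$$
*If $|x-a|\le e^{-2r}$ and $k\le\bar p$, both $P^k(x)/P^k(a)$ and $DP^k(x)/DP^k(a)$ lie in $[0.9,1.1]$.*

Put $c_0=c/36$. Fix an integer $R_0$ such that Lemma 1.2 holds for $r\ge R_0$, and such that
$$\delta_0:=e^{-R_0}/3\le\delta_1/2,\qquad c_0e^{R_0/20}\ge4e^2.$$

**Conventions.** We shall choose a large integer $R$, then a larger integer $N$, and finally a small $b$. The letter $C$ denotes constants depending only on $d,\Lambda,R_0$. Constants $C_R$ may also depend on $R$.

## 2. Critical pairs for Hénon-like endomorphisms

### 2.1. Initial settings

Let $a\in\Lambda$. Fix $\epsilon_1>0$, small compared with $\eta$, such that $\beta-|a|>2\epsilon_1$ on $\Lambda$. The box $\mathcal D=[-\beta+\epsilon_1,\beta-\epsilon_1]\times\mathbb B$ is mapped into itself by $f$. We have
$$\|Df\|\le7,\qquad\|\wedge^2Df\|\le7b.$$
Put $\mathbf e=(1,0)$. A vector $v$ is *horizontal* if $|v_y|\le\sqrt b\,|v_x|$.

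Given an orbit $z_j=(x_j,y_j)$ in $\mathcal D$ and a vector $w_0$, we write
$$w_j=Df^j(z_0)w_0,\quad W_j=|w_j|,\quad M_{j,k}=\|Df^{k-j}(z_j)\|,\quad S(k)=\sum_{j<k}\frac{M_{j+1,k}W_j^2}{W_k}.$$
The sum $S(k)$ measures distortion. The lemmas of this section are proved in §§8–9.

**Lemma 2.1.** *There are $\lambda_0,c'\in(0,1)$, depending only on $\Lambda$ and $R_0$, with the following property. If $w_0$ is horizontal and $|x_j|>\delta_0$ for $j<n$, then $w_n$ is horizontal and $W_n\ge c'e^{\lambda_0n}W_0$. If also $|x_n|\le\delta_0$, then $c'$ can be replaced by $c_0$.*

We put
$$\lambda_1=\min\Big(\lambda_0,\frac{0.45}{A_0}\Big),\quad A=\frac4{\lambda_1},\quad\alpha=\frac{\lambda_1}{100},\quad K=\frac{120}{c_0c'},\quad\kappa=b^{1/50},\quad L=\log\frac1\kappa.$$

### 2.2. Future and past of a vector

A point $z$ is *$n$-expanding* if $|Df^j(z)\mathbf e|\ge\kappa^j$ for $j\le n$. With $w_j=Df^j(z)\mathbf e$, we then define the linear forms
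$$\sigma_j^z(u)=\langle Df^j(z)u,w_j\rangle/W_j^2.$$
Note that $\sigma_0^z(u)=u_x$ and $\sigma_j^z(\mathbf e)=1$.

**Lemma 2.2.** *If $z$ is $n$-expanding and $j\le n$, then*
$$|Df^j(z)u-\sigma^z_j(u)w_j|\le b^{j/2}|u|,\qquad\|\sigma^z_n-\sigma^z_j\|\le b^{\max(j,1)/2}.$$
*Moreover $\sigma_n^z$ is a $\sqrt b$-Lipschitz function of $(z,a)$ on the set of $n$-expanding points.*

Let $v$ be a unit vector at $z\in\mathcal D$. A *history of length $m$* for $(z,v)$ is an orbit $z_{-m},\dots,z_0=z$ in $\mathcal D$, together with vectors $w_{-m},\dots,w_0=v$ such that $Df(z_{-j})w_{-j}=w_{-j+1}$ and $|w_{-j}|\le K^j$.

**Lemma 2.3.** *Let $(z,v)$ and $(z',v')$ have histories of length $m\ge1$ for the parameters $a$ and $a+\Delta$. Assume $|z'_{-m}-z_{-m}|+|\Delta|\le K^{-10m}$. Then $\zeta=z'-z$ satisfies*
$$|\zeta\wedge v|\le\sqrt b\,(|\zeta|^2+|\Delta|)+\kappa^m,\qquad|v'\wedge v|\le\sqrt b\,(|\zeta|+|\Delta|)+\kappa^m.$$

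### 2.3. Critical pairs

For an integer $r\ge R_0$ put $m(r)=\lceil3r/L\rceil$, so that $\kappa^{m(r)}\le e^{-3r}$.

**Definition.** The set $\mathcal C_r(a)$ of *critical pairs of order $r$* consists of the pairs $(z,v)$ such that, with $m=m(r)$:

- $(z,v)$ has a history of length $m$;
- $f(z)$ is $m$-expanding;
- the number $\Theta_m:=\sigma_m^{f(z)}(Df(z)v)$ satisfies $|\Theta_m|\le e^{-r}$.

Partition $X\times[-3,3]$ into at most $CK^{10(d+1)m}$ cells on which $|z-z'|+|a-a'|\le K^{-10m}$. Choose one history for each critical pair. Its *class* is the cell containing $(z_{-m},a)$. The number of classes of order $r$ is at most
$$Ce^{\theta r},\qquad\theta=30(d+1)(\log K)/L.\tag{4}$$

**Lemma 2.4.**

(a) *We have $\mathcal C_{r+1}(a)\subset\mathcal C_r(a)$, and $|x|\le0.6\,e^{-r}+2b$ on $\mathcal C_r(a)$. A pair with a history of length $1$ and with $|x|\le\delta_0$ lies in $\mathcal C_{R_0}(a)$.*

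(b) *If $(z,v)\in\mathcal C_r(a)$ and $f(z)$ is $k$-expanding, then*
$$|Df^{k+1}(z)v|\le2e^{-r}|Df^k(f(z))\mathbf e|+b^{(k+1)/5}.$$

(c) *If $(z,v)\in\mathcal C_r(a)$ and $(z',v')\in\mathcal C_r(a+\Delta)$ have the same class, then $\zeta=z'-z$ satisfies*
$$|\zeta|\le5e^{-r}+|\Delta|,\qquad|\zeta\wedge v|\le\sqrt b\,(|\zeta|^2+|\Delta|)+e^{-3r}.$$

## 3. Itineraries

**Definition.** Take $w_0=\mathbf e$ at a point $z_0$, and let $p$ be the first time with $W_p\ge e^{3r/2}$. The point is *$r$-regular* if $p\le Ar$ and if, for all $k\le p$,
$$W_k\ge c/2,\qquad S(k)\le e^{2r}.$$

Since $\|Df\|\le7$, we always have $p\ge3r/4$.

**Lemma 3.1.** *If $R_0\le r\le2N$ and $(z,v)\in\mathcal C_r(a)$, then $z_0=f(z)$ is $r$-regular, with $p+1\le A_0r$. If $r=2N$, then for $k\le N$,*
$$W_k\ge\tfrac c2e^{\lambda k},\qquad|x_k|\ge\tfrac c2(k+1)^{-2}.$$

*Proof.* When $b=0$ we have $S(k)=\sum_{j<k}W_j/|2x_j|$, and the inequalities follow with room to spare from Lemmas 1.2 and 2.4(a). Only times up to $2A_0N$ are involved, so they persist for $b$ small. ∎

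**Definition.** Let $z_0\in\mathcal D$ with $|x_0|>\delta_0$, and let $w_0$ be horizontal. The *itinerary* is the following sequence of *free times*. Time $0$ is free. Suppose $t$ is free.

- If $|x_t|>\delta_0$, put $r(t)=0$. The next free time is $t'=t+1$.
- If $|x_t|\le\delta_0$, call $t$ a *return*. Its *depth* is $r(t)=\sup\{r:(z_t,w_t/W_t)\in\mathcal C_r(a)\}$. The return is *controlled* if $3(r(t)+1)\le Lt$ and $z_{t+1}$ is $r(t)$-regular. In that case the next free time is $t'=t+1+p$, with $p$ as in the definition of regularity. Otherwise the itinerary stops.

The itinerary *reaches $k$* if all returns $t<k$ are controlled. A return is *deep* if $r(t)\ge R$. Let $H(t,k)$ be the sum of the depths of the deep returns in $[t,k)$, and put $H(k)=H(0,k+1)$. Finally put
$$\Sigma(k)=\sum_{t<k,\ t\text{ free}}e^{1.05\,r(t)}W_t.$$

The following is proved in §9.4.

**Proposition 3.2.** *Suppose the itinerary reaches $k$.*

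(a) *At a free time $t\le k$, the vector $w_t$ is horizontal and $W_j\le KW_t$ for all $j\le t$. In particular a return $t$ has a history of length $t$, and its depth is at least $R_0$.*

(b) *Let $t<k$ be a return of depth $r$. For $t\le j\le t'$,*
$$C^{-1}e^{-1.05r}\le W_j/W_t\le15e^{r/2}.$$
*If $t^+\le k$ is the next return, then $W_{t^+}\ge4e^{0.45r}W_t$.*

(c) *For a free time $t\le k$, we have $W_k\ge C_R^{-1}W_t\exp\big(\lambda_1(k-t)-7H(t,k)\big)$.*

(d) *We have $S(k)\le C\,\Sigma(k)$.*

(e) *For every $J\ge0$,*
$$\sum_{J\le j<k}M_{j+1,k}\le CW_k\sum_{t<k\text{ free},\ t'>J}e^{4r(t)}/W_t.$$

# Part II. Properties of most maps

## 4. The large deviation estimate

Consider an itinerary that reaches $k$. If $k$ is a deep return, we allow ourselves to replace $r(k)$ by any integer in $[R,r(k)]$. The pair at time $k$ is still critical of that order, by Lemma 2.4(a). With this convention all depths are taken finite.

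A deep return $t\le k$ is *essential* if $\Sigma(t)\le e^{0.7r(t)}W_t$.

**Lemma 4.1.** *The depths of the essential returns add up to at least $H(k)/7$.*

*Proof.* Put $U(t)=\Sigma(t)/W_t$. By Lemma 2.1, $U\le C$ at the first return. By Lemma 2.1 and Proposition 3.2(b), consecutive returns $t<t^+$ with $r=r(t)$ satisfy
$$U(t^+)\le\tfrac14e^{-0.45r}\big(U(t)+e^{1.05r}\big)+C.$$
Put $u=\max(\log U,0.6R)$. For $R$ large we obtain
$$u(t^+)\le\max\big(u(t)-0.45r,\ 0.6r,\ 0.6R\big).$$
After the last return, define the next value of $u$ by the right-hand side.

A return that is not deep does not increase $u$. An essential return increases it by at most $0.6r$. An inessential deep return has $u>0.7r$, so it decreases $u$ by at least $0.1r$. Since $u$ starts at its minimal value $0.6R$, the inessential depths add up to at most six times the essential ones. ∎

**Proposition 4.2.** *Let $s>0$ and $E\subset[-3,3]$. Suppose that to each $\xi\in E$ is attached a parameter in $\Lambda$ and an itinerary with $W_0\ge1$ that reaches $k$ and has $H(k)\ge s$. Assume:*

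> **(Sep)** *If $\xi,\xi'\in E$ have an essential return at the same time $t$, with the same depth $r$ and the same class, and if $|\xi'-\xi|\le e^{-0.8r}/W_t(\xi)$, then $|\xi'-\xi|\le Ce^{-r}/W_t(\xi)$.*

*Then the outer measure of $E$ is at most $8\exp(-s/70+\alpha k/140)$.*

*Proof.* Fix the times $t_1<\dots<t_l$, the depths $r_i$ and the classes of the essential returns. Let $E'$ be the corresponding subset of $E$. Put
$$\rho_i(\xi)=e^{-0.8r_i}/W_{t_i}(\xi)\le1,\qquad\epsilon_i=Ce^{-0.2r_i},$$
where $C\ge1$ is the constant of (Sep). Since $t_{i+1}$ is essential,
$$\rho_{i+1}\le1/\Sigma(t_{i+1})\le e^{-r_i}/W_{t_i}\le\epsilon_i\rho_i.$$
Let $O_i$ and $O_i'$ be the unions, over $\xi\in E'$, of the open intervals centered at $\xi$ with radii $\rho_i(\xi)$ and $\epsilon_i\rho_i(\xi)$. Then $O_{i+1}\subset O_i'$, $E'\subset O_l'$ and $|O_1|\le8$.

By Vitali's lemma there are disjoint intervals, with centers $\xi_n\in E'$ and radii $\rho_i(\xi_n)/3$, such that each $\xi\in E'$ satisfies $|\xi-\xi_n|\le\rho_i(\xi_n)$ and $\rho_i(\xi)\le2\rho_i(\xi_n)$ for some $n$. By (Sep), $|\xi-\xi_n|\le\epsilon_i\rho_i(\xi_n)$. So $O_i'$ is covered by the intervals with centers $\xi_n$ and radii $3\epsilon_i\rho_i(\xi_n)$. Hence $|O_i'|\le9\epsilon_i|O_i|$, and $E'$ has outer measure at most $8\prod_i9\epsilon_i$.

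By Lemma 4.1, $\sum r_i\ge s/7$. We sum over times, depths and classes, using (4), and obtain the bound
$$8e^{-s/70}\Big(1+\sum_{r\ge R}Ce^{(\theta-0.1)r}\Big)^k\le8e^{-s/70}\exp\big(Cke^{-R/20}\big).$$
This proves the proposition for $R$ large. ∎

## 5. The parameter selection

### 5.1. The induction

Let $r\ge2N$ and $(z,v)\in\mathcal C_r(a)$. Consider the itinerary of $z_0=f(z)$ with $w_0=\mathbf e$. Let $p$ be the first time with $W_p\ge e^{3r/2}$, and put $n=\min(p,\lfloor Ar\rfloor)\ge3r/4$.

The pair *fails at time $k$* if $k$ is the least integer in $[N,n)$ such that the itinerary reaches $k$ and $H(k)>\alpha k$. Put $\Omega_{2N-1}=\Lambda$, and
$$\Omega_r=\{a\in\Omega_{r-1}:\text{no pair of }\mathcal C_r(a)\text{ fails}\},\qquad\Omega=\bigcap_r\Omega_r.$$

**Lemma 5.1.** *Let $a\in\Omega_{r-1}$ and $(z,v)\in\mathcal C_r(a)$. Let $k$ be the failure time, or $k=n$ if the pair does not fail. Then the itinerary reaches $k$, and*
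$$r(t)\le\alpha t+C\quad(t<k),\qquad W_t\ge\tfrac c2e^{\lambda_1t/2}\quad(t\le k).\tag{5}$$
*Deep returns occur only after a time that tends to infinity with $R$. If the pair does not fail, then $f(z)$ is $r$-regular.*

*Proof.* By Lemma 3.1 and induction on $r$, the images of critical pairs of order $r'<r$ are $r'$-regular.

Our pair lies in $\mathcal C_{2N}(a)$. So by Lemmas 3.1 and 2.4(a), a return $t\le N$ has depth at most $2\log(t+1)+C$. This gives the claim about deep returns. A return $t\in[N,k)$ has depth at most $\max(R,\alpha t)=\alpha t$. Since $\alpha A=1/25$, in both cases $r(t)<r$ and $3(r(t)+1)\le Lt$. So these returns are controlled.

The bound on $W_t$ follows from Lemma 3.1 for $t\le N$. For $t>N$ it follows from Proposition 3.2(c), since $H(0,t)\le\alpha t$.

If the pair does not fail, this bound forces $p\le Ar$, so $k=p$. For $j\le p$, Proposition 3.2(d) then gives
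$$S(j)\le Cr\,e^{1.05r/25}e^{3r/2}\le e^{2r}.\qquad∎$$

### 5.2. Transversality

**Lemma 5.2.** *Let $a\in\Omega_{r-1}$, and let $(z,v)\in\mathcal C_r(a)$ fail at time $k$. Let $t\le k$ be an essential return of depth $r_*\le r/2$. Let $(z',v')\in\mathcal C_r(a+\Delta)$ have the same class as $(z,v)$, with $|\Delta|\le e^{-0.8r_*}/W_t$. Then the orbit of $z_0'=f_{a+\Delta}(z')$ satisfies*
$$|z'_t-z_t|\ge\tfrac c8|\Delta|W_t-Ce^{-r/2}.$$

*Proof.* We write $\epsilon$ for quantities that are as small as we wish once $R$, $N$ and $1/b$ are large. Throughout, $j\le t$.

*The parameter derivative.* By (5), each free time $s<k$ has $s'\le2s+C$. So (5) and Proposition 3.2(e) give
$$\sum_{J<i\le j}M_{i,j}\le Ce^{-\lambda_1J/5}W_j,\qquad\sum_{0\le i\le j}M_{i,j}\le CW_j.\tag{6}$$
Fix $J$, independently of $R$, such that the first bound is at most $\frac c4W_j$ and $|\sum_{i\le J}1/DP^i(a)|\ge\frac{3c}4$. This is possible by (1) and (3). For $R$ large we have $t>J$.

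Since $z_0$ is within $O(e^{-2N}+b)$ of $(a,0)$, we have $\mathbf e=w_i/DP^i(a)+O(\epsilon)$ for $i\le J$. Hence the vectors $T_j=\sum_{i=0}^jDf^{j-i}(z_i)\mathbf e$ satisfy
$$|T_j|\le CW_j,\qquad|T_t|\ge\tfrac c4W_t.$$

*The initial displacement.* By Lemma 2.4(c), we can write $z'-z=sv+u$ with $|s|\le5e^{-r}+|\Delta|$ and $|u|\le\epsilon|\Delta|+e^{-2r}$. Put $\zeta_j=z_j'-z_j$. Then
$$\zeta_0=\Delta\mathbf e+s\,Df(z)v+O(\epsilon|\Delta|+e^{-2r}).$$
By Lemma 2.4(b) and (5),
$$|s\,Df^{j+1}(z)v|\le C(\epsilon|\Delta|+e^{-2r})W_j+e^{-r}2^{-j}.$$

*The nonlinear terms.* Taylor's formula gives
$$\zeta_j=Df^j(z_0)\zeta_0+\sum_{i<j}Df^{j-i-1}(z_{i+1})\big(\Delta\mathbf e+O(b|\Delta|+|\zeta_i|^2)\big).$$
With (6), this yields
$$|\zeta_j-\Delta T_j|\le C(\epsilon|\Delta|+e^{-2r})W_j+e^{-r}2^{-j}+C\sum_{i<j}M_{i+1,j}|\zeta_i|^2.\tag{7}$$
Put $h=|\Delta|+e^{-2r}$. Since $t$ is essential, $S(j)\le Ce^{0.7r_*}W_t$. Since also $W_t<e^{3r/2}$, we get $hS(j)\le\epsilon$.

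We claim that $|\zeta_j|\le C_*hW_j+e^{-r}2^{-j}$ for a constant $C_*$ independent of $R$. If this holds for all $i<j$, the last sum in (7) is at most $C(C_*^2\epsilon h+e^{-2r})W_j$. So (7) gives the claim at $j$, provided we choose $C_*$ large and then $\epsilon$ small.

At $j=t$, (7) now gives
$$|\zeta_t|\ge\tfrac c8|\Delta|W_t-Ce^{-2r}W_t-e^{-r},$$
and we conclude using $W_t<e^{3r/2}$. ∎

### 5.3. The measure of the selected set

**Proposition 5.3.** *The set $\Lambda\setminus\Omega$ has outer measure at most $Ce^{-\alpha N/150}$.*

*Proof.* Fix $r\ge2N$, a class of order $r$, and a time $k$. Let $E$ be the set of $a\in\Omega_{r-1}$ for which some pair in this class fails at time $k$. Choose one such pair for each $a\in E$.

If $k$ is a deep return, replace $r(k)$ by $\min(r(k),\lceil\alpha k\rceil)$. We still have $H(k)\ge\alpha k$, and by (5) all depths are at most $r/2$.

We check (Sep). Let $a,a+\Delta\in E$ share an essential return $t$, of depth $r_*$ and of the same class, with $|\Delta|\le e^{-0.8r_*}/W_t$. Lemmas 5.2 and 2.4(c) give
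$$\tfrac c8|\Delta|W_t-Ce^{-r/2}\le|z_t'-z_t|\le5e^{-r_*}+|\Delta|.$$
By Lemma 5.1, $W_t\ge16/c$ for $R$ large. So $|\Delta|\le Ce^{-r_*}/W_t$, as required. By Proposition 4.2, $E$ has outer measure at most $8e^{-\alpha k/140}$.

Moreover $E$ is empty unless $k\ge r/2$. For $r=2N$ this is the condition $k\ge N$. For $r>2N$, the pair did not fail as an element of $\mathcal C_{r-1}(a)$, so $k\ge3(r-1)/4$.

Summing over $k$ and over the classes, we find that $\Omega_{r-1}\setminus\Omega_r$ has outer measure at most $Ce^{\theta r-\alpha r/280}\le Ce^{-\alpha r/300}$. It remains to sum over $r\ge2N$. ∎

We fix $N$ so that this bound is less than $\eta/4$.

## 6. The SRB measure and its basin

Let $a\in\Omega$. The image of every critical pair of order $r$ is now $r$-regular. So a return is uncontrolled exactly when $3(r(t)+1)>Lt$. We call such a return *close*.

### 6.1. Horizontal curves

A *horizontal curve* is a $C^2$ graph $\gamma(x)=(x,g(x))$ over an interval, contained in $\mathcal D\cap\{|x|>\delta_0\}$, with $|g'|\le\sqrt b$ and $|g''|\le1$. At $\gamma(x)$ we take $w_0=\gamma'(x)$. The point is *tame* if it has no close return.

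**Lemma 6.1.** *Let $n\ge1$ and let $\epsilon$ be small. Suppose $|x'-x|S(j)\le\epsilon$ for $j\le n$, where $S$ refers to $\gamma(x)$. Then for $j\le n$ the orbit of $\gamma(x')$ satisfies*
$$|z_j'-z_j-(x'-x)w_j|\le C\epsilon|x'-x|W_j,\qquad|w_j'-w_j|\le C\epsilon W_j.$$

*Proof.* Put $h=|x'-x|$. We have $h\le7\epsilon$, and $M_{0,j}\le7S(j)W_j$ for $j\ge1$. The two left-hand sides are respectively at most
$$M_{0,j}h^2+C\sum_{i<j}M_{i+1,j}|z'_i-z_i|^2\quad\text{and}\quad M_{0,j}h+C\sum_{i<j}M_{i+1,j}|z_i'-z_i|\,|w_i'|.$$
By induction, $|z_i'-z_i|\le2hW_i$ and $|w_i'|\le2W_i$ for $i<j$. The lemma follows. ∎

**Lemma 6.2.** *On every horizontal curve, the points with a close return at time $t$ have measure at most $e^{-Lt/300}$. Almost every tame point satisfies $H(k)\le\alpha k$ for all large $k$.*

*Proof.* Property (Sep) follows from Proposition 3.2(d), Lemma 6.1, and Lemma 2.4(c) with $\Delta=0$.

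For the first claim, replace the depth of the close return by $s=\lfloor Lt/4\rfloor$ and apply Proposition 4.2. For the second, apply that proposition with $s=\alpha k$ and use the Borel–Cantelli lemma. ∎

### 6.2. Stable leaves and unstable arcs

The following is proved in §9.5.

**Lemma 6.3.** *There is a function $h(x,y)$ on $\mathbb R\times\mathbb B$, with $h(x,0)=x$, such that $h(x,y)-x$ is $C\sqrt b$-Lipschitz and the following holds. If $(x,0)$ is a tame point of the line $y=0$, at distance more than $\sqrt b$ from $\partial\mathcal D$, then its orbit is asymptotic to that of $(h(x,y),y)$ for every $y$.*

**Lemma 6.4.** *There are $\ell>0$, an integer $n_*$ and an interval $I_*$ near $a$, with $\ell$, $n_*$ and $|I_*|$ independent of $b$, such that the following holds. For almost every tame point $\gamma(x)$ of a horizontal curve, there is a set of times $n$ of lower density at least $4/5$, along which $W_n\to\infty$, such that:*

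- *the interval of radius $\ell/W_n$ around $x$ contains an interval $U$ of length at least $1/(C_RW_n)$;*
- *for some $n'\in[n,n+n_*]$, the map $f^{n'}\circ\gamma$ sends $U$, with distortion at most $C_R$, onto a graph over $I_*$ of slope at most $\sqrt b$;*
- *the $j$-th preimage of this graph along the orbit, parametrized by $I_*$, is $C_Re^{-\lambda_1j/2}$-Lipschitz.*

*Proof.* Suppose $H(k)\le\alpha k$ for large $k$. Consider the times $n$ such that $H(j,n)\le5\alpha(n-j)$ for all $j<n$. By Pliss' lemma they have lower density at least $4/5$.

For such an $n$ and a free time $t<n$, we have $r(t)\le R+5\alpha(n-t)$. So Proposition 3.2(b)–(d) gives
$$W_j\le C_Re^{-\lambda_1(n-j)/2}W_n,\qquad S(j)\le C_RW_n\qquad(j\le n).$$
For $\ell$ small, Lemma 6.1 applies on the interval of radius $\ell/W_n$ around $x$. Its image at time $n$ is a graph over an interval of length at least $\ell$. The slope is at most $C_Rb$, because $W_{n-1}\le C_RW_n$.

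Preimages of $0$ are dense and $\Lambda$ is compact. So there are $n_*$ and $\ell_1>0$ such that every interval of length $\ell$ in $[-\beta,\beta]$ has a subinterval mapped onto $[-2\ell_1,2\ell_1]$ by some $P^i$, $i<n_*$, with derivative bounded below. Let $I_*$ be the middle third of $P([\ell_1,2\ell_1])$. For $b$ small, at most $n_*$ further iterates of a piece of our graph give the required graph over $I_*$. ∎

Let $\Gamma=I_*\times\{0\}$, and let $T$ be the set of tame points in the middle third of $\Gamma$. By Lemma 6.2, $T$ has positive length. By Lemma 6.3, the leaves $y\mapsto(h(x,y),y)$ define a uniformly bi-Lipschitz *holonomy* from $T$ into every graph over $I_*$ of slope at most $\sqrt b$. It sends each point to an asymptotic one.

### 6.3. Construction of the measure

**Proposition 6.5.** *There is an ergodic SRB measure $\mu$, with one positive and $d-1$ negative exponents, whose basin contains almost every tame point of every horizontal curve.*

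*Proof.* *Step 1: a zero–one law.* Let $Y$ be an invariant Borel set that contains every point asymptotic to one of its points. Suppose $Y$ contains a set of positive measure of tame points of some horizontal curve. Apply Lemma 6.4 at a density point of this set. We obtain graphs over $I_*$ on which the measure of the complement of $Y$ tends to $0$. By holonomy, $Y$ contains almost all of $T$.

Hence, for a continuous function $\varphi$, the upper limit of the Birkhoff averages takes a single value at almost every tame point of every horizontal curve. The same holds for the lower limit.

*Step 2: an invariant measure.* Lift the length measure of $\Gamma$ to $\mathcal D^{\mathbb N}$ by giving each point a constant, artificial past. Let $\hat\nu_n$ be the average of its first $n$ images under $\hat f(z_0,z_{-1},\dots)=(f(z_0),z_0,\dots)$.

Call *arc* a map $I_*\to\mathcal D^{\mathbb N}$ whose $0$-th coordinate is a graph of slope at most $\sqrt b$, and whose $j$-th coordinate is $C_Re^{-\lambda_1j/2}$-Lipschitz. Arcs form a compact set.

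By Fatou's lemma, the set of points of $\Gamma$ for which $i$ is a time of Lemma 6.4 has measure bounded below, on average over $i$. For each $i$, Vitali's lemma provides disjoint intervals $U$ as in that lemma, whose total length is at least a fixed fraction of this measure. Therefore, for large $n$,
$$\hat\nu_n\ge\int\mathrm{Leb}_{\hat\gamma}\,dm_n(\hat\gamma),$$
where $m_n$ is a measure on arcs with mass bounded below. Along a subsequence we obtain
$$\hat\nu\ge\int\mathrm{Leb}_{\hat\gamma}\,dm(\hat\gamma),\qquad m\ne0.\tag{8}$$
Here $\hat\nu$ is invariant and is carried by true backward orbits. So $m$-almost every arc lies in one unstable set.

*Step 3: identification of $\mu$.* By the ergodic decomposition and (8), almost every point of $m$-almost every arc projects into the basin of some ergodic measure. By holonomy, the same is true of almost every point of $T$. By Step 1, applied to a countable dense set of functions, this ergodic measure is almost surely the same one, $\mu$. Its basin contains almost every tame point of every horizontal curve.

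Let $\hat\nu'$ be the restriction of the right-hand side of (8) to the points projecting into this basin. It is nonzero, by holonomy. The restriction of $\hat\nu$ to these points is a multiple of $\hat\mu$, so $\hat\nu'\le\mathrm{const}\cdot\hat\mu$.

*Step 4: the SRB property.* Let $Z$ be as in (SRB). Since $f$ is Lipschitz, each $\hat f^n(Z)$, $n\ge0$, has the same property, and so is $\hat\nu'$-null. If $\hat\mu(Z)>0$, these sets cover $\hat\mu$-almost every point by ergodicity. Then $\hat\nu'=0$, a contradiction.

Differentiating along arcs gives $\|Df^j(z_{-j})\|\ge C_R^{-1}e^{\lambda_1j/2}$ for all $j$, at $\hat\nu'$-almost every point. So the top exponent is at least $\lambda_1/2$. The two largest exponents add up to at most $\log7b<0$, so all the others are negative. ∎

### 6.4. The basin

Let $\mathcal T$ be the set of points of $\mathcal D\cap\{|x|>\delta_0\}$ that are tame for $w_0=\mathbf e$. By Fubini's theorem, almost every point of $\mathcal T$ lies in the basin of $\mu$.

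**The basin is large.** By Lemma 6.2, the basin misses volume at most $Ce^{-L/300}$ in $\mathcal D\cap\{|x|>\delta_0\}$. For $b$ small, $f$ maps each segment $\{\epsilon_1\le\pm x\le\delta_0,\ y=\text{const}\}$ onto a horizontal curve. So in the region $\epsilon_1\le|x|\le\delta_0$ the basin misses volume at most $Ce^{-L/300}/\epsilon_1$. The rest of $\mathcal K_a$ has volume at most $\epsilon_1$ times a constant depending only on $d$. Thus $\mu$ is physical, and its basin misses volume less than $\eta$.

**Orbits avoiding $\mathcal D$.** An orbit in $\mathcal K_a$ that never enters $\mathcal D$ has $x_j>\beta-\epsilon_1>1$ for $j\ge1$. Horizontal vectors are expanded along it. So it is not a sink, and each line $y=\text{const}$ contains at most two points with such an orbit.

**Orbits avoiding $\mathcal T$.** Let $z\in\mathcal D$ have no iterate in $\mathcal T$. Choose $n_0\in\{0,1\}$ with $|x_{n_0}|>\delta_0$. Inductively, let $t_{i+1}$ be the time of the close return of $(z_{n_i},\mathbf e)$, and put $n_{i+1}=n_i+t_{i+1}+1$.

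For $i\ge1$, the point $z_{n_i}$ is the image of a critical pair of order $r=\lfloor Lt_i/4\rfloor\ge2N$. By Lemma 5.1 its itinerary reaches $3r/4$. Hence
$$t_{i+1}\ge Lt_i/10,\qquad n_i\le4t_i\le40\,t_{i+1}/L.\tag{9}$$

**There is no sink.** By Proposition 3.2(a), $W_t\ge1/K$ at every free time, including close returns. So, by (9), every orbit in $\mathcal D$ contains arbitrarily long segments whose derivative has norm at least $1/K$. This is impossible on a sink.

**The basin is full when $|\det Df|\ge b^q$.** In this case $f$ is injective on balls of radius $b^q/C$. So for every Borel set $Z$,
$$\mathrm{vol}(f^{-1}Z)\le Cb^{-q(d+1)}\mathrm{vol}(Z).$$
Let $Z_t$ be the set of points with a close return at time $t$. Its volume is at most $Ce^{-Lt/300}$. Since $1/b=e^{50L}$, the set $\bigcup_{n\le40t/L}f^{-n}(Z_t)$ has volume at most $\exp(C_qt-Lt/300)$, with $C_q$ independent of $b$. This is summable for $b$ small.

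By (9) and the Borel–Cantelli lemma, almost every point of $\mathcal D$ has an iterate in $\mathcal T$. Preimages of null sets are null, so almost every point of $\mathcal K_a$ lies in the basin.

## 7. Proofs of the theorems

### 7.1. Proof of Theorem A

Items 2 and 3 hold for $a\in\Omega$, by §6. By Proposition 5.3, $\Omega$ contains a Borel set that misses measure less than $\eta/2$ in $\mathcal N$.

Choose a compact set $\Lambda'\subset(-2,1/4)\setminus\mathcal N$ that misses measure less than $\eta/2$ in $[-2,1/4]\setminus\mathcal N$. By compactness, it suffices to prove item 1 near a given $a\in\Lambda'$.

The bounded orbits of $P_a$ that are not attracted to the cycle form a nowhere dense, uniformly expanding compact set $F$. For $b$ small, $f$ has a sink near the cycle. Every point whose first coordinate lies outside a prescribed neighborhood $U$ of $F$ is attracted to this sink or leaves $X$. Over a fixed neighborhood of $F$, horizontal vectors remain horizontal and are uniformly expanded. So there is no other sink.

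Let $z\in\mathcal K_a$ lie outside the basin. Its orbit stays over $U$. Arbitrarily small segments through $z$ in the line $y=\text{const}$ are therefore mapped, with bounded distortion, onto graphs of a fixed length. If $U$ was chosen small enough, a fixed proportion of each graph does not lie over $U$. So on this line, $z$ is not a density point of the part of $\mathcal K_a$ outside the basin. By Fubini's theorem, that part has volume zero. ∎

### 7.2. Proof of Theorem B

It suffices to treat $d=2$. We first find a cycle whose multiplier equals $-1$ and has zero derivative in $a$.

*Step 1: the cycle.* Let $g_\pm(u)=\pm\sqrt{u-a}$ and $G_n^\pm=g_-\circ g_+^n\circ g_\pm$. By Koenigs' linearization at $\beta$, the functions $(2\beta)^n(G_n^\pm+\beta)$ converge uniformly on a complex neighborhood of $(u,a)=(0,-2)$. Their limits $h^\pm$ satisfy $h^\pm>0$ and $\partial_uh^\pm\ne0$ at that point.

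Fix a large $k$, put $G_1=G_n^+$ and $G_2=G_{n+k}^-$, and consider the system
$$\xi_1^2+a=G_1(\xi_2,a),\qquad\xi_2^2+a+t=G_2(\xi_1,a),\qquad4\xi_1\xi_2=-\partial_uG_1\,\partial_uG_2.\tag{10}$$
It describes a cycle of multiplier $-1$ for the quadratic map, modified by adding $t$ at the passage through $\xi_2$. The points preceding $\xi_1$ and $\xi_2$ are near $-\sqrt2$ and $\sqrt2$ respectively. All points of the cycle other than $\xi_1,\xi_2$ have $|x|>1/2$.

The derivative of $a+\beta(a)$ at $-2$ is $2/3$. So the first two equations, with $\xi_1=\xi_2=0$, have a solution with $0<a_n+2=O(4^{-n})$ and $t_n=O(4^{-n})$. Substitute
$$\xi_i=4^{-n}X_i,\qquad a=a_n+16^{-n}s,\qquad t=t_n+16^{-n}\tau.$$
As $n\to\infty$, the rescaled system converges, with all derivatives, to
$$X_1^2+\tfrac23s=c_1X_2,\qquad X_2^2+\tfrac23s+\tau=c_2X_1,\qquad4X_1X_2=-c_1c_2,$$
where $c_1=\partial_uh^+(0,-2)$ and $c_2=4^{-k}\partial_uh^-(0,-2)$. Its solutions form a regular curve, parametrized by $X_1=(c_1^2c_2)^{1/3}\chi$ with $\chi\ne0$. Along this curve,
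$$\tau=(c_1^4c_2^2)^{1/3}\Big[\chi^2+\frac1{4\chi}+\Big|\frac{c_2}{c_1}\Big|^{2/3}\Big(\chi-\frac1{16\chi^2}\Big)\Big].$$
For $k$ large this has a nondegenerate minimum near $\chi=1/2$. So for $n$ large, $t$ has a critical point $(a_*,t_*)$ along the solution curve of (10).

At that point $dt=0$ and $d\xi_1\ne0$. The multiplier is not $1$, so $\xi_1$ is locally a smooth function of $(a,t)$, and hence $da\ne0$. The multiplier is constant along the curve. Its partial derivative in $a$ therefore vanishes at $(a_*,t_*)$.

*Step 2: realization in the plane.* Let $\psi$ be a smooth function equal to $1$ near $(0,\sqrt2)$ and supported within distance $1/4$ of that point. Put
$$B_0(x,y)=\big(t_*\,\psi(x,y/\epsilon),\ \epsilon x\big).$$
For $\epsilon$ small and then $n$ large, $B_0$ has $C^2$-norm at most $b/2$. The cycle lifts to a periodic orbit, near which the first coordinate of the map does not depend on $y$.

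Near $\xi_1$, the first coordinate of the return map is $F_a=Q_a\circ P_a$, where $Q_a$ is a local diffeomorphism. The multiplier of its fixed point is $-1+O((a-a_*)^2)$. Center the coordinate at this fixed point, and remove the quadratic term by a quadratic change of variable. In the new coordinate $u$,
$$F_a(u)=-u+O(|(u,a-a_*)|^3).$$

*Step 3: the sinks.* The map $\tilde F_a(u)=-u+e^{-1/u^2}\sin(1/u)$ has the attracting cycles $\{\pm1/(\pi j)\}$ for all large odd $j$. The function $Q_a^{-1}\circ\tilde F_a-P_a$ vanishes at $(\xi_1,a_*)$ together with its first two derivatives.

Multiply it by a cutoff function of $(x,y,a)$, at scale $\epsilon'$, around the periodic point over $\xi_1$ and the parameter $a_*$. The product has $C^2$-norm $O(\epsilon')$. Add it to the first coordinate of $B_0$. For all $a$ near $a_*$, the new return map has first coordinate $\tilde F_a$ near $u=0$, and it does not depend on $y$ there. So it has infinitely many sinks. ∎

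# Part III. Analytic bounds

## 8. One-dimensional bounds

*Proof of Lemma 1.1.* We argue by induction on $n$; the case $n=0$ is trivial. Put $x_j=P^j(x)$, and let $I\ni x$ be the maximal interval on which $P^n$ is monotone.

Suppose $P^n(I)$ does not contain $(-2\delta,2\delta)$. Then an endpoint of $I$ is sent into $(-2\delta,2\delta)$ by $P^n$, and to $0$ by some $P^j$ with $j<n$. Put $k=n-j-1$. The interval $[a,x_{j+1}]$ has length at least $\delta^2/4$, and $P^k$ maps it diffeomorphically onto an interval of length at most $3\delta$.

At both endpoints $|DP^k|\ge\frac c9e^{\lambda k}$, by (1) and by induction. By the minimum principle this holds on the whole interval, so $e^{\lambda k}\le108/(c\delta)$. On the other hand $|P^k(a)|<2\delta$, so (1) gives $(k+1)^2>c/(2\delta)$. These two bounds are incompatible for $\delta$ small.

Hence $P^n(I)\supset(-2\delta,2\delta)$. By the Koebe principle, $|DP^n(x)|$ is at least $1/9$ of the derivative at the preimage of $0$ in $I$. We conclude by (2). ∎

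*Proof of Lemma 1.2.* The bounds on $\bar p$ follow from (1) and from $|DP|\le4$. By (1), the sum is at most $2e^{3r/2}(A_0r)^3/c$, which is less than $e^{2r}/100$ for $r$ large.

Write $a_k=P^k(a)$ and $x_k=P^k(x)=a_k(1+\tau_k)$. Then
$$x_k-a_k=(x-a)DP^k(a)\prod_{i<k}(1+\tau_i/2),\qquad DP^k(x)=DP^k(a)\prod_{i<k}(1+\tau_i).$$
By induction $|\tau_k|\le2e^{-2r}|DP^k(a)/a_k|$. So $\sum_{k<\bar p}|\tau_k|\le1/50$, and $|\tau_{\bar p}|\le1/50$ for $r$ large. ∎

*Proof of Lemma 2.1.* By Mañé's theorem and the compactness of $\Lambda$, there is $n_0$ such that $|DP^{n_0}|\ge3$ along orbits that avoid $(-\delta_0/2,\delta_0/2)$ for $n_0$ steps.

For $b$ small, horizontal vectors remain horizontal outside $\{|x|\le\delta_0\}$. Over at most $n_0$ such steps, they grow by at least $2/3$ of the one-dimensional derivative. Cut the orbit into blocks of length $n_0$ and a shorter final block. Each full block expands by at least $2$. The final block expands by at least $\frac23\delta_0^{n_0}$. If $|x_n|\le\delta_0$, it expands by at least $\frac23\cdot\frac c9$, by Lemma 1.1 with $\delta=3\delta_0/2$. Take $\lambda_0=(\log2)/n_0$. ∎

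## 9. Bounds for nearly rank-one maps

### 9.1. Proof of Lemma 2.2

The component of $Df^ju$ orthogonal to $w_j$ has norm
$$|w_j\wedge Df^ju|/W_j\le(7b/\kappa)^j|u|\le b^{j/2}|u|.$$
This is the first claim. Next, a direct computation gives
$$(\sigma_{j+1}-\sigma_j)(u)=\frac{\langle w_j\wedge Df^ju,\ w_j\wedge Df(z_j)^Tw_{j+1}\rangle}{W_j^2W_{j+1}^2}.$$
Put $j'=\max(j,1)$. The numerator, as a linear form in $u$, is bounded by $(Cb)^{j'}$ and is $(Cb)^{j'}$-Lipschitz in $(z,a)$. For $j\ge1$ this is because $\wedge^2Df$ is $Cb$-bounded and $Cb$-Lipschitz. For $j=0$ it is because $\mathbf e\wedge Df^Tw_1=\mathbf e\wedge(D_zB)^Tw_1$.

The denominator is at least $\kappa^{6j'}$ and is $C^{j'}$-Lipschitz. So both the norm and the Lipschitz constant of $\sigma_{j+1}-\sigma_j$ are at most $(Cb\kappa^{-12})^{j'}\le b^{0.7j'}$. Summing over $j$ proves the lemma. ∎

### 9.2. Proof of Lemma 2.3

In this proof the index $j$ stands for time $-j$. Put $\zeta_j=z'_{-j}-z_{-j}$ and $\eta_j=|\zeta_j|^2+|\Delta|$. We have $|\zeta_j|\le K^{-9m}$ and $K^{-j}\le|w_j|\le K^j$. Moreover
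$$\zeta_{j-1}=Df(z_{-j})\zeta_j+q_j,\qquad|q_j|\le2\eta_j.$$
The $y$-components of $q_j$ and $w_{j-1}$ are at most $b\eta_j$ and $bK^j$. Hence
$$|\zeta_{j-1}\wedge w_{j-1}|\le Kb\,\big(|\zeta_j\wedge w_j|+K^j\eta_j\big),$$
and by iteration
$$|\zeta_j\wedge w_j|\le(Kb)^{m-j}K^m+\sum_{i>j}(Kb)^{i-j}K^i\eta_i.\tag{11}$$

Write $\zeta_j=s_jw_j+u_j$ with $u_j\perp w_j$, so that $|u_j|\le K^j|\zeta_j\wedge w_j|$. Pushing forward gives $\zeta_0=s_jv+Df^ju_j+\sum_{1\le i\le j}Df^{i-1}q_i$. This bounds $s_j$, and we obtain
$$|\zeta_j|\le K^j|\zeta_0|+2K^{3j}|\zeta_j\wedge w_j|+K^j\sum_{1\le i\le j}K^i\eta_i.$$

Put $\epsilon=b^{1/8}$ and $Y=\max_j\epsilon^j|\zeta_j|$. Multiply the last inequality by $\epsilon^j$ and use (11), together with $Kb\le\epsilon K^3$. This gives
$$Y\le|\zeta_0|+2(\epsilon K^4)^m+2\sum_{i=1}^m(\epsilon K^4)^i\eta_i.$$
Since $(\epsilon K^4)^i|\zeta_i|^2\le K^{-5m}Y$, the quadratic terms contribute at most $Y/2$. Therefore
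$$Y\le2|\zeta_0|+|\Delta|+\kappa^m.$$
Inserting $|\zeta_i|\le\epsilon^{-i}Y$ into (11) with $j=0$ gives
$$|\zeta_0\wedge v|\le(K^2b)^m+Cb^{3/4}(Y^2+|\Delta|),$$
which implies the first estimate.

In the same way,
$$|w'_{j-1}\wedge w_{j-1}|\le Kb\,\big(|w_j'\wedge w_j|+K^{2j}(|\zeta_j|+|\Delta|)\big).$$
Hence $|v'\wedge v|\le(K^3b)^m+Cb^{7/8}(Y+|\Delta|)$, which implies the second estimate. ∎

### 9.3. Proof of Lemma 2.4

A vector with a history has $|v_y|\le Kb$. Put $\Theta_k=\sigma_k^{f(z)}(Df(z)v)$ whenever $f(z)$ is $k$-expanding. Then
$$\Theta_k=2xv_x+\sigma_k^{f(z)}(D_zB\,v),\qquad|\Theta_l-\Theta_k|\le7b^{\max(k,1)/2}\quad(k\le l).\tag{12}$$
For $k\ge m(r)$, the last bound is at most $e^{-3r}$.

Item (a) follows from (12). For its last claim, note that $m(R_0)=1$ and that $f(z)$ is near $(a,0)$.

For (b), put $V_k=|Df^k(f(z))\mathbf e|\le7^k$. For $k\ge1$, Lemma 2.2 and (12) give
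$$|Df^{k+1}(z)v|\le|\Theta_k|V_k+7b^{k/2}\le2e^{-r}V_k+14\cdot7^kb^{k/2}.$$
For $k=0$, we have $|Df(z)v|\le2|xv_x|+b\le e^{-r}+3b$. Both bounds imply (b).

For (c), the second inequality is Lemma 2.3. Divide the first identity of (12) by $v_x$, and compare the two pairs using Lemma 2.2. This gives
$$2|x'-x|\le3e^{-r}+Cb\,\big(|\zeta|+|\Delta|+|v'\wedge v|\big).$$
Also $|\zeta|\le2|x'-x|+3|\zeta\wedge v|$. With Lemma 2.3, we get $|\zeta|\le5e^{-r}+|\Delta|$. ∎

### 9.4. Proof of Proposition 3.2

*A linear inequality.* For times $j\le t_1<\dots<t_l=k$ we have
$$\frac{M_{j,k}}{W_k}\le\frac{M_{j,t_1}}{W_{t_1}}+\sum_{i<l}(7b)^{t_i-j}\frac{W_j\,M_{t_i,t_{i+1}}}{W_{t_i}W_{t_{i+1}}}.\tag{13}$$
To see this, push forward a unit vector from time $j$. At time $t_i$, its component orthogonal to $w_{t_i}$ has norm at most $(7b)^{t_i-j}W_j/W_{t_i}$. Its parallel component grows exactly like $W$. So the ratio of its norm to $W$ increases between $t_i$ and $t_{i+1}$ by at most the $i$-th term of the sum.

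With unit steps and $W_0=1$, inequality (13) gives
$$M_{j,k}\le\begin{cases}C\,7^jW_k&\text{if }W_i\ge c/2\text{ for }i\le k,\\ C\,7^j\kappa^{-j-1}W_k&\text{if }W_i\ge\kappa^{i/2}\text{ for }i\le k.\end{cases}\tag{14}$$

*One block.* Assume that (a) holds at a controlled return $t$ of depth $r$, and normalize $W_t=1$. Put $V_i=|Df^i(z_{t+1})\mathbf e|$ and $m=m(r)$.

We have $m(r+1)\le\min(t,p)$. So the pair at time $t$ satisfies the first two conditions defining $\mathcal C_{r+1}(a)$. Since it does not belong to that set, $|\Theta_{m(r+1)}|>e^{-r-1}$. By (12), $|\Theta_i|\ge e^{-r-2}$ for $m\le i\le p$. Hence $W_{t+1+i}\ge e^{-r-2}V_i$ for these $i$.

For $i<m$, we use $W_{t+1+i}\ge7^{-m}W_{t+1+m}$ and $V_m\ge\frac c27^{-m}V_i$. Since $7^{2m}\le49e^{r/20}$, and by Lemma 2.4(b), we obtain for all $i\le p$
$$C^{-1}e^{-1.05r}V_i\le W_{t+1+i}\le2e^{-r}V_i+b^{(i+1)/5}.\tag{15}$$
As $c/2\le V_i\le7e^{3r/2}$, this gives the first part of (b). Moreover $W_{t'}\ge e^{r/2-2}$. So $W_j\le15e^2W_{t'}$ throughout the block, and in particular $w_{t'}$ is horizontal.

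The second part of (b) now follows from Lemma 2.1 and the choice of $R_0$. More precisely,
$$W_{t^+}\ge4e^{0.45r}e^{\lambda_0(t^+-t')}W_t.\tag{16}$$
Together with Lemma 2.1, these bounds prove (a) by induction along the itinerary, with our value of $K$.

*Proof of (c).* If the return $t$ is not deep, then $t'-t\le A_0r$ by Lemma 3.1. So (16) gives $W_{t^+}\ge e^{\lambda_1(t^+-t)}W_t$. If it is deep, then $\lambda_1(t'-t)\le\lambda_1(A+1)r\le5r$, so the same bound holds with an extra factor $e^{-5r}$.

Multiply these bounds. Use Lemma 2.1 before the first return, and use (b) or Lemma 2.1 after the last one. This proves (c).

*Distortion in one block.* For a free time $t$ with $r=r(t)$, and for $t<k\le t'$, we claim that
$$M_{t,k}W_t\le Ce^{1.05r}W_k,\qquad\sum_{t\le j<k}M_{j+1,k}W_j^2\le Ce^{1.05r}W_tW_k.\tag{17}$$
If $t$ is not a return, this follows from $W_{t+1}\ge\delta_0W_t$. Otherwise, normalize $W_t=1$ and write $k=t+1+l$.

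By Lemma 2.2, $M_{t+1,k}\le3V_l$. With (15), this gives the first inequality and bounds the term $j=t$ of the sum. By (15), the other terms add up to at most
$$\sum_{i<l}M_{t+2+i,k}\big(8e^{-2r}V_i^2+2b^{2(i+1)/5}\big).$$
The first part is at most $8V_l$, because $z_{t+1}$ is $r$-regular. The second part is at most $CV_l$, by the first case of (14) applied to the orbit of $z_{t+1}$. The lower bound in (15) completes the proof of (17).

*Proof of (d) and (e).* Let $s\le j<s'$, with $s$ free and $j<k$, and put $s_*=\min(s',k)$. Apply (13) from time $j+1$, cutting at $s_*$ and at the later free times. By (a) and the first inequality of (17),
$$\frac{M_{j+1,k}}{W_k}\le\frac{M_{j+1,s_*}}{W_{s_*}}+C\sum_{j<t<k,\ t\text{ free}}(7b)^{t-j-1}\frac{e^{1.05r(t)}}{W_t}.\tag{18}$$

Multiply (18) by $W_j^2$ and sum over $j$. The first terms are bounded by (17), block by block. In the other terms we use $W_j\le KW_t$ and sum the geometric series. This gives (d).

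For (e), sum (18) over $j\ge J$. By (17) and the lower bound in (b), the first terms coming from the block of $s$ add up to at most $Ce^{4r(s)}/W_s$. The other terms are again summed as a geometric series. ∎

### 9.5. Proof of Lemma 6.3

Let $G$ be the compact set of points of $\mathcal D$ that are $n$-expanding for every $n$. Write $\sigma_n^z(u)=u_x+\langle s_n(z),u_y\rangle$. By Lemma 2.2, $s_n$ converges on $G$ to a function $s$ that is bounded by $\sqrt b$ and $\sqrt b$-Lipschitz. Extend $s$ to $\mathbb R^d$ with the same bounds.

Put $h(x,y)=\xi(1)$, where
$$\xi'(\tau)=-\langle s(\xi(\tau),\tau y),y\rangle,\qquad\xi(0)=x.\tag{19}$$
By Gronwall's lemma, $h(x,y)-x$ is $C\sqrt b$-Lipschitz.

Let $z=(x,0)$ be as in the statement. A return $t$ of its itinerary has depth at most $Lt/3$. So Proposition 3.2(a),(b) gives $W_j\ge\kappa^{j/2}$ for all $j$.

Fix $y$ and $n$. Solve (19) with $s_n$ in place of $s$, in the open set where $|Df^j\mathbf e|>\kappa^j$ for $1\le j\le n$. The velocity $u$ of the curve $(\xi(\tau),\tau y)$ lies in $\ker\sigma_n$. By Lemma 2.2,
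$$|Df^ju|\le2(7^j+1)b^{j/2}\le b^{j/3}\qquad(1\le j\le n).$$
So each point $z'$ of the curve satisfies $|x'-x|\le\sqrt b$ and
$$|z_j'-z_j|\le b^{j/3}\qquad(1\le j\le n).\tag{20}$$
Consequently $\|Df(z_j')-Df(z_j)\|\le Cb^{\max(j,1)/3}$. By the second case of (14), for $k\le n$,
$$|Df^k(z')\mathbf e-w_k|\le CW_k\sum_{j<k}49^j\kappa^{-j-2}b^{\max(j,1)/3}\le W_k/2.$$
Thus the curve cannot leave the open set, and it is defined up to $\tau=1$.

As $n\to\infty$, a subsequence of these curves converges to a curve in $G$. The limit solves (19) and satisfies (20) for all $j$. By uniqueness, its endpoint is $(h(x,y),y)$. ∎
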